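# A CHARACTERIZATION OF THE SMOOTHNESS CLASSES IN WHICH DIFFUSIONS CAN BE REVERSED IN TIME

Claude

*Autonomous unpublished manuscript*

We ask when the solution of a possibly degenerate Itô equation, run backward in time, is again a diffusion. Smoothness of the coefficients is not enough. We construct a planar diffusion with smooth bounded coefficients whose present position reveals its whole past with probability arbitrarily close to one, so that its reversal is not a semimartingale on any time interval. Such an example exists in a Denjoy–Carleman class exactly when the class is not quasi-analytic. In a quasi-analytic class, every diffusion reverses from every initial law. For Lipschitz coefficients, we show that the existence of a density suffices, although the integrability hypothesis of the classical reversal theorems can fail.

**1. Introduction.** A Markov process run backward is a Markov process. Whether a diffusion run backward is a diffusion is a more delicate question, with a long history going back to Nelson (1967), Anderson (1982) and Föllmer (1985). Walsh (1982) showed that even the semimartingale property can be lost under reversal. Karatzas, Schachermayer and Tschiderer (2018) give an account of the subject.

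For Itô equations with degenerate noise, the standard answers are those of Haussmann and Pardoux (1986) and of Millet, Nualart and Sanz (1989). Both assume that the solution has a density and that certain derivatives of this density are locally integrable. These hypotheses concern the unknown law of the solution. It is natural to ask whether they are needed, and in particular whether enough smoothness of the coefficients makes them superfluous. We know of no earlier answer to these questions, and we answer them here.

In Section 2 we recall the classical theorems and the two cases which they leave undecided. We then prove a reversal criterion which involves no derivatives of the law. It is a variant of Jacod's criterion for the enlargement of a filtration.

In Section 3 we construct a smooth diffusion in the plane which stores its past in the digits of one coordinate. This is the main new construction of the paper. Its reversal fails to be a semimartingale on every interval. The same equation shows that the classical integrability hypothesis does not follow from the existence of a density.

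Section 4 collects what we need from Malliavin calculus and from the theory of orbits of vector fields. The arguments there adapt known ones. They show that with quasi-analytic coefficients, the dimension of the law cannot grow over positive times.

Section 5 contains the positive results and the characterization. Theorem 5.1 states that a diffusion with Lipschitz coefficients reverses as soon as it has a density. Theorem 5.3 states that all diffusions with coefficients in a given Denjoy–Carleman class reverse if and only if the class is quasi-analytic.

**2. Limitations of the classical reversal theorems.** Let $W=(W^1,\dots,W^m)$ be a standard Wiener process, and let $X_0$ be an independent random point of $\mathbb R^d$. We study the equation

$$
(1)\qquad dX_t=b(X_t)\,dt+\sum_{k=1}^m\sigma_k(X_t)\,dW^k_t
$$

under the following standing assumption.

ASSUMPTION 2.1. The maps $b,\sigma_1,\dots,\sigma_m:\mathbb R^d\to\mathbb R^d$ are globally Lipschitz.

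We denote by $\mu_t$ the law of $X_t$. For $s<t$ we write

$$W^{s,t}=(W_{t-v}-W_t)_{0\le v\le t-s},$$

and $\mathbb W$ stands for Wiener measure on the relevant time interval.

There is a random homeomorphism $\phi_{s,t}$ of $\mathbb R^d$, which is a measurable function of $W^{s,t}$, such that $X_t=\phi_{s,t}(X_s)$. It is a diffeomorphism if the coefficients are smooth with bounded derivatives; see Chapter 4 of Kunita (1990). In particular, after completion,

$$
(2)\qquad \mathcal G_{s,t}:=\sigma(X_t,W^{s,t})=\sigma(X_s,W^{s,t}).
$$

Fix $T>0$ and put $\bar X_v=X_{T-v}$. Suppose that $\mu_t$ has a density $p_t$ for each $t>0$, and let $a=\sum_k\sigma_k\sigma_k^{\top}$. Millet, Nualart and Sanz (1989), improving on Haussmann and Pardoux (1986), proved that $\bar X$ is a diffusion with drift $-b+p^{-1}\operatorname{div}(ap)$, provided that

$$
(3)\qquad \int_s^T\!\!\int_K|\operatorname{div}(a p_t)|\,dx\,dt<\infty
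\qquad\text{for all } s>0 \text{ and all bounded } K .
$$

They also proved that (3) is necessary if the reversed drift is required to be locally integrable in the mean. Reversal theorems under entropy or stationarity hypotheses are found in Quastel (2002), in Cattiaux, Conforti, Gentil and Léonard (2023) and in Da Costa and Pavliotis (2023).

Two cases remain. The density may exist without being known to satisfy (3), or there may be no density at all. The second case is common for degenerate equations started at a point. To treat both, we ask for integrability of the drift along paths instead of in the mean. Below, $\nabla\sigma_k$ is the Jacobian matrix of $\sigma_k$, set equal to zero where it does not exist.

DEFINITION 2.2. We say that $X$ *reverses on* $[s,T]$ if there is a Borel map $u:[s,T]\times\mathbb R^d\to\mathbb R^m$ with $\int_s^T|u(t,X_t)|^2dt<\infty$ almost surely, such that

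$$B_v=W_{T-v}-W_T-\int_{T-v}^Tu(t,X_t)\,dt,\qquad 0\le v\le T-s,$$

is a Wiener process for the filtration $\{\mathcal G_{T-v,T}\}_v$, and

$$
(4)\qquad d\bar X_v=\Big(-b+\sum_k\big(\nabla\sigma_k\,\sigma_k+u_k(T-v,\cdot)\,\sigma_k\big)\Big)(\bar X_v)\,dv+\sum_k\sigma_k(\bar X_v)\,dB^k_v .
$$

REMARK 2.1. The coefficients of (4) are functions of time and of the current position. Hence $\bar X$ is also a semimartingale in its own filtration, with the same drift. When (3) holds, uniqueness of the semimartingale decomposition shows that this drift is the classical one.

We shall obtain reversal from the condition

$$
(\mathrm J_{s,t})\qquad \operatorname{Law}(X_t,W^{s,t})\ll\mu_t\otimes\mathbb W .
$$

This is the condition of Jacod (1985) for the enlargement of the filtration of $W^{s,t}$ by $X_t$. Enlargement of filtrations was applied to time reversal by Pardoux (1986) and by Jacod and Protter (1988).

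LEMMA 2.3. (i) *If $\operatorname{Law}(X_t,W^{s,t})\ll\nu\otimes\mathbb W$ for some $\sigma$-finite measure $\nu$, then $(\mathrm J_{s,t})$ holds.*

(ii) *If $(\mathrm J_{s,t})$ holds for every deterministic starting point, then it holds for every initial law.*

PROOF. For (i), let $F(y,w)$ be the density and put $\bar F(y)=\int F(y,w)\,\mathbb W(dw)$. Then $\mu_t=\bar F\nu$, and $F/\bar F$ is a density with respect to $\mu_t\otimes\mathbb W$.

For (ii), let $N$ be a $\mu_t\otimes\mathbb W$-null set, with sections $N_y$. The set $\{y:\mathbb W(N_y)>0\}$ is $\mu_t$-null. It is therefore null for the law $\mu_t^x$ of the solution started at $x$, for $\mu_0$-almost every $x$. For such $x$ the set $N$ is $\mu^x_t\otimes\mathbb W$-null, so that $\mathbb P^x\{(X_t,W^{s,t})\in N\}=0$. It remains to integrate in $x$. $\square$

PROPOSITION 2.4. *Suppose that $(\mathrm J_{s,t})$ holds for all $t\in(s,T]$. Suppose also that either the $\sigma_k$ are of class $C^2$, or $\mu_t$ has a density for all $t\in[s,T]$. Then $X$ reverses on $[s,T]$.*

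PROOF. We first find the drift of the reversed noise. Under $\mu_T\otimes\mathbb W$, the second coordinate $w$ is a Wiener process independent of the first coordinate. In the filtration which they generate, the density process of $\operatorname{Law}(X_T,W^{s,T})$ therefore has the form $Z=Z_0+\int\zeta\,dw$. Under $\operatorname{Law}(X_T,W^{s,T})$, the continuous process $Z$ never vanishes.

By Girsanov's theorem for absolutely continuous measures [Lenglart (1977)], the process $w-\int(\zeta/Z)\,dv$ is a Wiener process under this law. We thus obtain a measurable process $U^T$ such that $U^T_t$ is $\mathcal G_{t,T}$-measurable, $\int_s^T|U_t^T|^2dt<\infty$ almost surely, and

$$W_{T-v}-W_T-\int_{T-v}^TU^T_t\,dt$$

is a Wiener process for $\{\mathcal G_{T-v,T}\}_v$.

Next we show that $U^T_t$ is a function of $X_t$. For rational $T'\in(s,T)$, the same construction gives a process $U^{T'}$. By (2), we have $\mathcal G_{t,T}=\mathcal G_{t,T'}\vee\sigma(W^{T',T})$ for $s\le t\le T'$, and $W^{T',T}$ is independent of $\mathcal G_{s,T'}$. An independent enlargement preserves Wiener processes, so uniqueness of the decomposition gives $U^T=U^{T'}$ almost everywhere on $(s,T')\times\Omega$.

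Hence, for almost every $t$, the variable $U^T_t$ is measurable with respect to $\sigma(X_t,W^{t,T'})$ for all rational $T'>t$. Write a bounded function of $U_t^T$ as $F(X_t,W^{t,T})$. For each $x$, Blumenthal's law gives

$$\mathbb E\{F(x,W^{t,T})\mid W^{t,T'}\}\longrightarrow\mathbb E\{F(x,W^{t,T})\}\qquad\text{in }L^2\text{ as }T'\downarrow t .$$

Since $X_t$ is independent of $W^{t,T}$, it follows that $U_t^T$ is $\sigma(X_t)$-measurable. Conditioning $\arctan U^T$, componentwise, on $(t,X_t)$ under $dt\otimes\mathbb P$ then provides a Borel map $u$ with $U^T_t=u(t,X_t)$ almost everywhere.

Finally we derive (4). The process $\bar W_v=W_{T-v}-W_T$ is a semimartingale for $\{\mathcal G_{T-v,T}\}_v$, and $\bar X$ is continuous and adapted by (2). For $g\in C^2$, comparing Riemann sums evaluated at the left and right endpoints gives

$$
(5)\qquad \int_0^vg(\bar X)\,d\bar W^k=-\int_{T-v}^Tg(X_t)\,dW_t^k-\int_{T-v}^T(\nabla g\,\sigma_k)(X_t)\,dt .
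$$

If the laws $\mu_t$ have densities, then (5) extends to Lipschitz $g$. Indeed, the mollifications of $g$ converge uniformly, and their gradients converge boundedly and Lebesgue almost everywhere. Taking $g=\sigma_k$, summing over $k$ and using (1), we obtain (4). $\square$

**3. Smooth coefficients: a diffusion which remembers its past.** With smooth coefficients, it is not hard to destroy the semimartingale property at one isolated instant. One can adjoin to $W$ a Wiener integral with a flat integrand and use the results on Gaussian enlargements of Chaleyat-Maurel and Jeulin (1985). Away from that instant, such a process still reverses. In this section we construct an equation for which reversal fails on every interval.

We first fix a scale of smoothness.

ASSUMPTION 3.1. The sequence $M=(M_k)_{k\ge0}$ has $M_0=1$. The sequence $M_k/k!$ is nondecreasing and log-convex, and $M_{k+1}\le C^{k+1}M_k$ for some constant $C$.

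DEFINITION 3.2. A smooth function $f$ on $\mathbb R^d$ belongs to $C_b^M$ if, for some constants $C$ and $h$,

$$\|\partial^\alpha f\|_\infty\le Ch^{|\alpha|}M_{|\alpha|}\qquad\text{for all multi-indices }\alpha .$$

A function belongs to $C^M$ if bounds of this form hold on each compact subset of its domain.

These classes are stable under products, derivatives and composition, and under taking the reciprocal of a function bounded away from zero; see Bierstone and Milman (2004). The class is *quasi-analytic* if a function in $C^M$ on an interval vanishes identically whenever all its derivatives vanish at one point. By the Denjoy–Carleman theorem, this is the case if and only if $\sum_kM_k/M_{k+1}=\infty$.

The analytic class $M_k=k!$ and the larger class $M_k=k!\log^k(k+e)$ are quasi-analytic. The Gevrey classes $M_k=k!^{\rho}$ with $\rho>1$ are not.

For the rest of this section, we fix a class which is not quasi-analytic and a number $\varepsilon\in(0,1)$.

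LEMMA 3.3. *For every $r>0$ there is a smooth probability density $\chi$ supported in $[0,r]$ such that $\|\chi^{(k)}\|_\infty\le C_r2^kM_k$ for all $k$.*

PROOF. Given a summable sequence $a_0\ge a_1\ge\cdots>0$, Theorem 1.3.5 of Hörmander (1990) provides a smooth probability density supported in $[0,\sum a_k]$ whose $k$th derivative is bounded by $2^k/(a_0\cdots a_k)$. Take $a_0=\eta$ and $a_k=\min(\eta,M_{k-1}/M_k)$ for $k\ge1$. The sum tends to zero with $\eta$, and $a_k=M_{k-1}/M_k$ for all but finitely many $k$. $\square$

Let $\{(x_j,y_j)\}_{j\ge1}$ be dense in $\mathbb R\times(0,\infty)$. Choose $r_j\in(0,2^{-j}]$ so small that $2(r_j^2/y_j)^{1/4}\le\varepsilon2^{-j}$, and put

$$I_j=[y_j,\,y_j+r_j^2],\qquad H_j=[x_j,\,x_j+r_j]\times I_j .$$

We call the rectangles $H_j$ *holes*. Using Lemma 3.3, let $\chi_j$ be a probability density supported in $I_j$, and let $\theta_j$ be the distribution function of a density supported in $[x_j,x_j+r_j]$.

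Since $M_kM_l\le M_{k+l}$, we can choose numbers $\delta_j>0$ such that $\delta_{j+1}\le\delta_j/3$ and

$$\delta_j\,\|\theta_j^{(k)}\|_\infty\,\|\chi_j^{(l)}\|_\infty\le2^{-j}\,2^{k+l}M_{k+l}\qquad\text{for all }k,l\ge0 .$$

Define

$$
(6)\qquad g(x,y)=1+\sum_{j\ge1}\delta_j\theta_j(x)\chi_j(y),\qquad f=1/g .
$$

Then $1\le g\le2$, and both $g$ and $f$ belong to $C^M_b$. Our equation, for $X=(X^1,X^2)$, is

$$
(7)\qquad dX^1_t=dW_t,\qquad dX^2_t=f(X^1_t,X^2_t)\,dt .
$$

The second coordinate is a clock. It is delayed by $\delta_j$ if the path passes to the right of the hole $H_j$, and it is not delayed if the path passes to the left. A similar use of rapidly decreasing digits appears in Kupka's (1965) counterexample to Sard's theorem in infinite dimensions.

Started at the origin, the solution is $X_t=(W_t,Y_t(W))$. Here $Y(w)$ solves $\dot Y=f(w,Y)$ with $Y_0=0$, for any continuous path $w$. Let $G_T$ be the Borel set of paths $w$ on $[0,T]$, with $w_0=0$, for which $(w_t,Y_t(w))$ meets no hole. Let $G$ be the corresponding set of paths on $[0,\infty)$.

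LEMMA 3.4. *We have $\mathbb P\{W\in G\}\ge1-\varepsilon$.*

PROOF. Fix $j$, and put $z=x-x_j$ and $\ell=y_j+2r_j^2-y$. On the half-plane $y\le y_j+r_j^2$, consider the function

$$v(x,y)=\ell^{-1/4}e^{-z^2/(4\ell)} .$$

Since $1/2\le f\le1$,

$$\tfrac12v_{xx}+fv_y=\Big(\frac{(1-2f)z^2}{8\ell^2}-\frac{1-f}{4\ell}\Big)v\le0 .$$

Thus $v(X_t)$ is a bounded supermartingale until $Y$ reaches $y_j+r_j^2$, and after that time $X$ cannot meet $H_j$.

We have $v(0,0)\le y_j^{-1/4}$, while $v\ge(2er_j^2)^{-1/4}$ on $H_j$. The probability of meeting $H_j$ is therefore at most $(2er_j^2/y_j)^{1/4}\le\varepsilon2^{-j}$. Summing over $j$ completes the proof. $\square$

LEMMA 3.5. *For every $T>0$, the map $w\mapsto(w_T,Y_T(w))$ is injective on $G_T$. Moreover, if $y^*$ belongs to only finitely many of the intervals $I_j$, then only finitely many $w\in G_T$ satisfy $Y_T(w)=y^*$.*

PROOF. Let $w\in G_T$ and $y^*=Y_T(w)$. Let $\tau:[0,y^*]\to[0,T]$ be the inverse of the increasing function $Y(w)$, and put $\hat w=w\circ\tau$. Then

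$$
(8)\qquad \tau(y)=\int_0^yg(\hat w(v),v)\,dv .
$$

If $y_j\le y^*$, the continuous function $\hat w$ avoids $[x_j,x_j+r_j]$ on the interval $I_j\cap[0,y^*]$. Hence $\theta_j(\hat w)$ is constant on this interval, equal to some $e_j\in\{0,1\}$, and $e_j=1$ exactly when $\hat w(y_j)>x_j$.

The number $y^*$ and the digits $e_j$ determine $w$. Indeed, suppose that another path $w'\in G_T$ with the same $y^*$ has $\hat w'(y)>\hat w(y)$ for some $y$. Then the open region between the two graphs contains a point $(x_j,y_j)$, and the two paths have different $j$th digits. So the digits determine $\hat w$. They then determine $\tau$ by (8), and hence $w$.

Now let $A=\{j:y_j+r_j^2<y^*\}$ and $C=\{j:y^*\in I_j\}$. Taking $y=y^*$ in (8) and using (6), we find

$$
(9)\qquad \sum_{j\in A}\delta_je_j=T-y^*-\sum_{j\in C}\delta_je_j\int_0^{y^*}\chi_j(v)\,dv .
$$

Since $\sum_{i>j}\delta_i<\delta_j$, the left-hand side determines the digits $e_j$ for all $j\in A$. Thus $y^*$ and $(e_j)_{j\in C}$ determine $w$, which proves the second assertion. For $j\in C$ we have $e_j=\theta_j(w_T)$, which proves the first. $\square$

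THEOREM 3.6. *Let $X$ solve (7) with $X_0=0$, and let $T>0$.*

(i) *There is a Borel map $\Psi_T:\mathbb R^2\to C[0,T]$ such that $W|_{[0,T]}=\Psi_T(X_T)$ on the event $\{W\in G\}$. This event has probability at least $1-\varepsilon$.*

(ii) *The reversed process $\bar X$ is not a semimartingale on any nontrivial subinterval of $[0,T]$, in any filtration to which it is adapted.*

PROOF. By Lemma 3.5 and the Lusin–Souslin theorem, the continuous map $w\mapsto(w_T,Y_T(w))$, restricted to $G_T$, has a Borel image and a Borel inverse. Together with Lemma 3.4, this proves (i).

For (ii), let $t_0<\dots<t_N$ be a dyadic partition of a subinterval $[s,t]$ of $[0,T]$, and put

$$\alpha_i=\operatorname{sign}\big(\Psi_T(X_T)(t_{i-1})-\Psi_T(X_T)(t_i)\big).$$

These signs are functions of $\bar X_0$. Hence $\sum_i\alpha_i(W_{t_{i-1}}-W_{t_i})$ is the integral of a simple predictable process, bounded by one, with respect to $\bar X^1$ on $[T-t,T-s]$. For a semimartingale, such integrals are bounded in probability. On $\{W\in G\}$, however, they equal $\sum_i|W_{t_i}-W_{t_{i-1}}|$, which tends to infinity almost surely as the partition is refined. $\square$

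REMARK 3.1. The same argument runs forward in time. The variable $X_T$ is infinitely differentiable in the sense of Malliavin, and yet $W$ is not a semimartingale on any subinterval of $[0,T]$ once its filtration is enlarged by $X_T$.

The exceptional probability $\varepsilon$ cannot be removed, in any dimension.

PROPOSITION 3.7. *Suppose that the coefficients of (1) are smooth and bounded together with all their derivatives, and that $X_0$ is deterministic. Then there is no Borel map $\Psi$ with $W|_{[0,T]}=\Psi(X_T)$ almost surely.*

PROOF. Let $h_1,\dots,h_{d+1}:[0,T]\to\mathbb R^m$ be smooth, linearly independent and zero at the origin. For $z\in\mathbb R^{d+1}$, let $X^z$ solve (1) with $W$ replaced by $W+\sum_iz_ih_i$. By the standard theorem on dependence on parameters, we may take $z\mapsto X_T^z$ to be of class $C^1$.

If $\Psi$ existed, the Cameron–Martin theorem would give $\Psi(X^z_T)=W+\sum_iz_ih_i$ almost surely, for each $z$. By Fubini's theorem, $z\mapsto X_T^z$ would almost surely be injective outside a Lebesgue null set. No $C^1$ map from $\mathbb R^{d+1}$ to $\mathbb R^d$ has this property. Indeed, near a point of maximal rank it is, in suitable coordinates, a projection with fibers of positive dimension. $\square$

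If $X_0$ has a density in (7), then so does every $X_t$, because $\phi_{0,t}$ is a diffeomorphism. For this equation, condition (3) asks for the local integrability of $\partial_xp_t$. We now show that it usually fails.

PROPOSITION 3.8. *For equation (7), there is a residual set of probability densities $p_0$, in the metric of $L^1(\mathbb R^2)$, with the following property. For all $0<s<t$, the distribution $\partial_xp$ is not integrable on $(s,t)\times K$ for some bounded open set $K$. In particular, (3) fails.*

PROOF. It suffices to treat one pair of rationals $s<t$. For an initial law $\rho$, let $\mathfrak m^\rho=dr\,\mu_r(dx,dy)$. Write $\mathfrak m$ for this measure when the process starts at the origin.

The set $\Lambda=\limsup_jI_j$ is Lebesgue null and $\dot Y\ge1/2$, so that $Y_r\notin\Lambda$ for almost every $r$. Consider the analytic set

$$S=\{(r,w_r,Y_r(w)):\ s<r<t,\ w\in G,\ Y_r(w)\notin\Lambda\}.$$

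By Lemma 3.4, $\mathfrak m(S)>0$. By Lemma 3.5, every line parallel to the $x$-axis meets $S$ in a finite set. Choose a compact set $S_0\subset S$ with $\mathfrak m(S_0)>0$, and a bounded open box $Q=(s,t)\times K_1\times K_2$ containing it. Define

$$N(\rho)=\sup\Big\{\int\partial_x\psi\,d\mathfrak m^\rho:\ \psi\in C_c^\infty(Q),\ |\psi|\le1\Big\}.$$

This functional extends to a seminorm on signed measures, possibly taking the value $+\infty$. It is lower semicontinuous for weak convergence of probability measures.

We claim that $N(\delta_0)=\infty$. Otherwise $\partial_x\mathfrak m$ is a finite measure on $Q$; let $\lambda$ be its variation. Take $\kappa\in C_c^\infty(K_1)$ with $0\le\kappa\le1$ and $\kappa=1$ on the projection of $S_0$. For nonnegative test functions $\alpha(x)$ and $\beta(r,y)$, the choice $\psi=\kappa(x)\beta(r,y)\int_{-\infty}^x\alpha$ gives

$$\int\kappa\alpha\beta\,d\mathfrak m\le\|\alpha\|_{L^1}\int_Q\beta\,d\big(\lambda+\|\kappa'\|_\infty\mathfrak m\big).$$

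Thus $\kappa\mathfrak m\le dx\otimes\nu$ on $Q$, for a finite measure $\nu$ in the variables $(r,y)$. This forces $\mathfrak m(S_0)=0$, a contradiction.

For each $l$, the set of densities with $N\le l$ is closed. Suppose that it contained a ball of radius $3\delta$ about a density $p$, with $\delta\in(0,1)$. Then it would contain $(1-\delta)p+\delta q$ for every density $q$, and we would have $N(q)\le2l/\delta$. Letting $q$ converge weakly to $\delta_0$ would contradict the claim. Baire's theorem now shows that $N=\infty$ on a residual set. $\square$

**4. Malliavin calculus and the dimension of the law.** In the example of Section 3, new digits are written into the state at every moment. We now prepare the proof that this cannot happen with quasi-analytic coefficients. The plan is to bound the dimension of $\mu_t$ from below and from above by the same integer, independent of $t>0$.

The lower bound uses Bismut's (1981b) argument for the Malliavin matrix. The upper bound uses the orbits of the vector fields. Related descriptions of degenerate diffusions are given by Ichihara and Kunita (1974) and by Cass, Crisan, Dobson and Ottobre (2021). We include proofs, since we need versions which allow the rank of the Lie algebra to vary.

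Throughout this section, the coefficients are smooth and bounded together with all their derivatives, and $X_0=x$ is deterministic. Put

$$V_0=b-\tfrac12\sum_k\nabla\sigma_k\,\sigma_k,\qquad V_k=\sigma_k\quad(1\le k\le m).$$

Let $\mathfrak I$ be the ideal generated by $V_1,\dots,V_m$ in the Lie algebra generated by $V_0,\dots,V_m$. The function $n(y)=\dim\{U(y):U\in\mathfrak I\}$ is lower semicontinuous. We write $n=n(x)$, and $\mathcal H^n$ denotes the $n$-dimensional Hausdorff measure.

LEMMA 4.1. *For every $t>0$, we have $\mu_t\ll\mathcal H^n$.*

PROOF. We may assume that $n\ge1$. Let $J_t=\nabla\phi_{0,t}(x)$. The Malliavin derivative of $X_t$ is

$$D_r^kX_t=J_tJ_r^{-1}V_k(X_r),\qquad r\le t .$$

Hence the rank of the Malliavin matrix of $X_t$ is the dimension of

$$R_t=\operatorname{span}\{J_r^{-1}V_k(X_r):\ r\le t,\ 1\le k\le m\}.$$

By Blumenthal's law, $R=\bigcap_{t>0}R_t$ is deterministic. Moreover $R_t=R$ for $t$ less than an almost surely positive stopping time $\rho$.

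Fix $\xi\perp R$. Call a vector field $U$ *invisible* if $\langle\xi,J_r^{-1}U(X_r)\rangle=0$ for all $r<\rho$, almost surely. The fields $V_1,\dots,V_m$ are invisible. By Itô's formula,

$$d\langle\xi,J_r^{-1}U(X_r)\rangle=\langle\xi,J_r^{-1}[V_0,U](X_r)\rangle\,dr+\sum_k\langle\xi,J_r^{-1}[V_k,U](X_r)\rangle\circ dW^k_r .$$

If $U$ is invisible, the quadratic variation on the right vanishes before $\rho$, so each $[V_k,U]$ with $k\ge1$ is invisible. The remaining term then shows that $[V_0,U]$ is invisible. Thus every field of $\mathfrak I$ is invisible. Taking $r=0$, we conclude that $\dim R\ge n$.

Almost surely, then, some $n\times n$ principal submatrix of the Malliavin matrix is invertible. By the criterion of Bouleau and Hirsch (1991), the corresponding $n$ coordinates of $X_t$ have an absolutely continuous law on the event where that submatrix is invertible. Since the coordinate projections onto $\mathbb R^n$ of an $\mathcal H^n$-null set are Lebesgue null, the lemma follows. $\square$

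For the upper bound we pass to space-time. Let $\mathfrak L$ be the Lie algebra of vector fields on $\mathbb R^{1+d}$ generated by $A_0=\partial_t+V_0$ and $A_k=V_k$ for $1\le k\le m$. Its evaluation $\mathfrak L(q)$ at $q=(t,y)$ has dimension $n(y)+1$. We write $e^{vA}$ for the local flow of a vector field $A$.

ASSUMPTION 4.2. For every $A\in\mathfrak L$, we have $\nabla e^{vA}(q)\,\mathfrak L(q)=\mathfrak L(e^{vA}q)$ wherever the flow is defined.

The next lemma is Nagano's (1966) argument, with quasi-analyticity in place of analyticity.

LEMMA 4.3. *If the coefficients belong to a quasi-analytic class $C^M$, then Assumption 4.2 holds.*

PROOF. Let $A,U\in\mathfrak L$ and $\xi\perp\mathfrak L(q)$, and put

$$F(v)=\big\langle\xi,(\nabla e^{vA}(q))^{-1}U(e^{vA}q)\big\rangle .$$

The point $e^{vA}q$ and the matrix $(\nabla e^{vA}(q))^{-1}$ together solve an ordinary differential equation whose right-hand side is in $C^M$. Solutions of such equations are in $C^M$ by the theorem of Komatsu (1980), so $F\in C^M$.

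For every $l\ge0$, we have $F^{(l)}(0)=\langle\xi,(\operatorname{ad}_A^lU)(q)\rangle=0$. Hence $F$ vanishes identically. This gives $\mathfrak L(e^{vA}q)\subset\nabla e^{vA}(q)\mathfrak L(q)$, and reversing the flow gives the opposite inclusion. $\square$

LEMMA 4.4. *Under Assumption 4.2, each $\mu_t$ is carried by a Borel set of $\sigma$-finite $\mathcal H^n$-measure.*

PROOF. By the orbit theorem of Sussmann (1973) and Assumption 4.2, the orbits of $\mathfrak L$ are connected immersed submanifolds with tangent spaces $\mathfrak L(q)$. Let $\mathcal O$ be the orbit of $(0,x)$. It has dimension $n+1$, and time is a submersion on it. Each time slice of $\mathcal O$ is thus a second countable immersed manifold of dimension $n$. It is enough to prove that $(t,X_t)\in\mathcal O$ for all $t$, almost surely.

We first show that $n(X_t)=n$ for all $t$. Let $\phi^l_t$ be the flow obtained by replacing $W$, in the Stratonovich form of (1), by its $l$th dyadic piecewise linear interpolation. By the Wong–Zakai theorem for flows [Bismut (1981a), Chapter I], along a subsequence we have $\phi^l_t(y)\to\phi_{0,t}(y)$ locally uniformly in $(t,y)$, almost surely.

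The point $(t,\phi_t^l(y))$ lies in the orbit of $(0,y)$, so $n(\phi^l_t(y))=n(y)$. Lower semicontinuity gives $n(X_t)\le n$. Since all these maps are homeomorphisms, we also have $x_l:=(\phi_t^l)^{-1}(X_t)\to x$. Therefore

$$n\le\liminf_l n(x_l)=n(X_t).$$

Now let $\Sigma=\{q:\dim\mathfrak L(q)=n+1\}$, and fix $q\in\Sigma$. Choose $U_0,\dots,U_n\in\mathfrak L$ forming a basis of $\mathfrak L(q)$. For $a\in\mathbb R^{n+1}$ and $c\perp\mathfrak L(q)$, the map

$$(a,c)\longmapsto e^{a_0U_0}\circ\cdots\circ e^{a_nU_n}(q+c)$$

defines coordinates on a neighborhood of $q$, which we take to be the image of a product of small balls. In this neighborhood, each level set of $c$ lies in one orbit.

By Assumption 4.2, the coordinate fields $\partial/\partial a_i$ take their values in the spaces $\mathfrak L(\cdot)$. At points of $\Sigma$ they therefore span these spaces. Hence $A_kc=0$ on $\Sigma$ for $k=0,\dots,m$.

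Cover $\Sigma$ by countably many such neighborhoods, shrunk so that each coordinate map $c$ extends to a smooth function with compact support. For each of them, Itô's formula reads

$$dc(t,X_t)=A_0c(t,X_t)\,dt+\sum_kA_kc(t,X_t)\circ dW_t^k .$$

The path $(t,X_t)$ stays in $\Sigma$. So all the integrands vanish on any interval during which the path remains in the neighborhood, and $c(t,X_t)$ is constant on that interval. The orbit containing $(t,X_t)$ is thus a locally constant function of $t$, and it equals $\mathcal O$. $\square$

**5. Reversal for Lipschitz and for quasi-analytic coefficients.** We now settle the two cases left open in Section 2. We begin with the case where a density exists, and here we need nothing beyond Assumption 2.1.

The proof bounds a relative entropy by the mean logarithm of the Jacobian determinant of the flow. Estimates of this kind appear in Baxendale (1989) and in Fang, Luo and Thalmaier (2010).

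THEOREM 5.1. *Suppose that the coefficients are Lipschitz and that $\mu_s$ has a density for some $s\ge0$. Then $\mu_t$ has a density for every $t>s$, and $X$ reverses on $[s,T]$ for every $T>s$.*

PROOF. By Lemma 2.3(i) and Proposition 2.4, it is enough to prove that, for each $t>s$,

$$
(10)\qquad \operatorname{Law}(X_t,W^{s,t})\ll\mathrm{Leb}\otimes\mathbb W .
$$

This property is preserved by countable mixtures of the law of $X_s$. We may therefore assume that the density $p$ of $X_s$ is bounded and has bounded support.

Mollify the coefficients. The resulting maps $b^l$ and $\sigma_k^l$ are smooth, have the same Lipschitz bounds, and converge uniformly to $b$ and $\sigma_k$. Let $X^l$ be the corresponding solution started from $X_s$ at time $s$, and let $J^l$ be the Jacobian of its flow at $X_s$. Then $X_t^l\to X_t$ in $L^2$.

By Itô's formula,

$$\log\det J^l_t=\int_s^t\Big(\operatorname{div}b^l-\tfrac12\sum_k\operatorname{trace}\big((\nabla\sigma_k^l)^2\big)\Big)(X_r^l)\,dr+\sum_k\int_s^t\operatorname{div}\sigma_k^l(X^l_r)\,dW_r^k .$$

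Hence $\mathbb E\{\log\det J_t^l\}\ge-C(t-s)$, where $C$ does not depend on $l$.

Given $W^{s,t}$, the variable $X_t^l$ has a density, whose value at the point $X_t^l$ is $p(X_s)/\det J_t^l$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$. The relative entropy of $\operatorname{Law}(X^l_t,W^{s,t})$ with respect to $\gamma\otimes\mathbb W$ is then

$$\mathbb E\big\{\log p(X_s)-\log\det J_t^l+\tfrac12|X_t^l|^2\big\}+\tfrac d2\log2\pi ,$$

which is bounded above uniformly in $l$. Relative entropy is lower semicontinuous for weak convergence. Thus $\operatorname{Law}(X_t,W^{s,t})$ has finite entropy with respect to $\gamma\otimes\mathbb W$, and (10) follows. $\square$

REMARK 5.1. Theorem 5.1 applies to the densities of Proposition 3.8, for which (3) fails on every time interval. This does not contradict the necessity result of Millet, Nualart and Sanz (1989). The reversed drift is square integrable along almost every path, but it is not locally integrable in the mean.

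REMARK 5.2. The dimension two in Theorem 3.6 is the smallest possible. A scalar solution of (1) started at a point follows the equation $\dot x=b(x)$ up to a deterministic time, possibly zero or infinite. After that time it has a density [Nualart (2006), Theorem 2.3.1], and Theorem 5.1 applies.

When there is no density, we use Hausdorff measure in place of Lebesgue measure.

PROPOSITION 5.2. *Suppose that the coefficients are smooth and bounded together with all their derivatives, and that Assumption 4.2 holds. Then, for every initial law and all $0<s<T$, the process $X$ reverses on $[s,T]$.*

PROOF. By Proposition 2.4 and Lemma 2.3(ii), it is enough to prove $(\mathrm J_{s,t})$ for $0<s<t$ when $X_0=x$ is deterministic.

Put $n=n(x)$. By Lemma 4.4, the law $\mu_t$ is carried by a Borel set $E$ on which $\mathcal H^n$ is $\sigma$-finite. Given $W^{s,t}$, the law of $X_t$ is the image of $\mu_s$ under the diffeomorphism $\phi_{s,t}$, and this image is almost surely carried by $E$.

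By Lemma 4.1, we have $\mu_s\ll\mathcal H^n$. Diffeomorphisms preserve $\mathcal H^n$-null sets, so the conditional law of $X_t$ is almost surely absolutely continuous with respect to $\nu=\mathcal H^n|_E$. Hence $\operatorname{Law}(X_t,W^{s,t})\ll\nu\otimes\mathbb W$, and Lemma 2.3(i) applies. $\square$

REMARK 5.3. Assumption 4.2 also holds when $\mathfrak L$ has constant rank, or when the module which it generates over the smooth functions is locally finitely generated [Hermann (1962)]. Proposition 5.2 covers these cases as well.

We can now state the characterization.

THEOREM 5.3. *Let $M$ satisfy Assumption 3.1. The following statements are equivalent.*

(a) *The class $C^M$ is quasi-analytic.*

(b) *In every dimension, every solution of (1) with coefficients in $C_b^M$ reverses on $[s,T]$ for all $0<s<T$, whatever its initial law.*

(c) *For every $f\in C_b^M(\mathbb R^2)$, the solution of (7) started at the origin has, for at least one $T>0$, a reversal which is a semimartingale in its own filtration on at least one nontrivial subinterval of $[0,T]$.*

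PROOF. That (a) implies (b) follows from Lemma 4.3 and Proposition 5.2. That (b) implies (c) follows from Remark 2.1. If (a) fails, the function $f$ defined by (6) belongs to $C^M_b$, and Theorem 3.6(ii) shows that (c) fails. $\square$

Thus there is no intermediate behavior on the Denjoy–Carleman scale. Either every diffusion in the class reverses at all positive times, or the class contains a planar equation with additive noise whose reversal is nowhere a semimartingale.
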